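\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Hadamard matrices with Temperley--Lieb invariant]{Complex Hadamard matrices with Temperley--Lieb standard invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that there are complex Hadamard matrices whose subfactor has
principal graph $A_\infty$, or equivalently, whose quantum permutation group
is all of $S_N^+$. They exist in every even order $N\ge6$, and in every order
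with at least three prime factors. In order 6, almost every member of
Karlsson's three-parameter family has this property.
\end{abstract}
\maketitle

\section{Introduction}

The description of the complex Hadamard matrices has advanced from order 5
\cite{Haagerup} to order 6, through Karlsson's three-parameter family
\cite{Karlsson}, Sz\"oll\H{o}si's four-parameter construction \cite{Szollosi}
and the classification in \cite{WT}. One of the original reasons for seeking
such matrices comes from operator algebras. A complex Hadamard matrix of order
$N$ defines a commuting square, and thereby a hyperfinite subfactor of index
$N$, the spin model subfactor \cite{JS}. Its standard invariant is also the
representation theory of a subgroup of the quantum permutation group $S_N^+$
\cite{BanicaKac,BBS}.

The problem of computing this invariant was put forward by Jones
\cite[\S2.11]{Jones}. Complete answers have been obtained for Fourier matrices
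and for twisted tensor products of them \cite{Burstein,BBwalk}, and some
further families have been shown to have infinite depth \cite{Montgomery}. The
smallest conceivable invariant is that of Temperley and Lieb, which corresponds
to the principal graph $A_\infty$ and to the full quantum group $S_N^+$. The
question whether it ever occurs for $N>2$ appears to have remained open. Matrix
models that generate $S_N^+$ were constructed in \cite{BCF}, but they do not
come from Hadamard matrices.

In the present paper the question is answered in the affirmative, for every
even $N\ge6$ and for every $N$ with at least three prime factors, counted with
multiplicity (Theorem \ref{thm:main}). In order 6, the Temperley--Lieb
invariant is found for almost every member of Karlsson's family (Theorem
\ref{thm:six}). The proof follows the invariant along a curve of Hadamard
matrices as the curve enters a Fourier matrix. The first order terms leave
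linear constraints on the limit, and these turn out to be strong enough to
determine the invariant to all depths.

\section{Preliminaries}

Let $H$ be a complex Hadamard matrix of order $N$, so that its elements have
modulus one and $HH^\dagger=N$. Denote its rows by $h_r$, and let $P_{rs}$ be
the orthogonal projection of $\C^N$ onto the line spanned by the elementwise
quotient $h_r/h_s$. Then $P=(P_{rs})$ is a \emph{magic unitary}: a matrix of
projections in which every row and every column sums to 1.

A vector $\xi\in(\C^N)^{\otimes k}$ will be regarded as a function on the words
of length $k$ in $N$ letters. For a magic unitary $u$, let $\Fix_k(u)$ be the
space of all $\xi$ such that
\begin{equation}\label{eq:fix}
\sum_{s_1,\dots,s_k}u_{r_1s_1}\cdots u_{r_ks_k}\,\xi(s_1,\dots,s_k)
=\xi(r_1,\dots,r_k)\,1
\end{equation}
for all $r_1,\dots,r_k$, and put $\Fix_k(H)=\Fix_k(P)$. For a permutation
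matrix $\sigma$, the condition reads $\sigma^{\otimes k}\xi=\xi$, and $\sigma$
is then said to fix $\xi$.

For a noncrossing partition $\nu$ of $\{1,\dots,k\}$, let $\delta_\nu$ be the
indicator function of the words that are constant on the blocks of $\nu$. Let
$\NC_k$ be the span of the $\delta_\nu$. The following facts are standard
\cite{BanicaGeneric,BS}. One has $\NC_k\subset\Fix_k(u)$ for every magic
unitary, with equality for the universal one, which defines Wang's quantum
group $S_N^+$ \cite{Wang}. If there are at least four letters, the $\delta_\nu$
are linearly independent.

\begin{defn}
A complex Hadamard matrix $H$ is \emph{free} if $\Fix_k(H)=\NC_k$ for all $k$.
\end{defn}

Multiplying rows or columns by phases does not change $P$. Permuting columns
conjugates its entries by a fixed unitary, and permuting rows relabels the
letters. Freeness is therefore a property of the equivalence class of $H$. Its
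significance comes from the next theorem, which collects results of
\cite{Jones,BanicaKac,BBS,BBHopf}.

\begin{thm}\label{thm:known}
The spaces $\Fix_k(H)$ are the spaces of invariants of the smallest quantum
subgroup $G_H\subset S_N^+$ through which $P$ factors. They also form the
planar algebra of the spin model subfactor of $H$ (or of its dual, depending on
conventions). In particular, for $N\ge4$ the following are equivalent: $H$ is
free; $G_H=S_N^+$; the subfactor has Temperley--Lieb standard invariant, with
principal graph $A_\infty$.
\end{thm}

One further result will be imported. It was derived by Banica
\cite{BanicaMax} from the classification of subfactors of index 5 \cite{IMPPS}.

\begin{thm}\label{thm:five}
No compact quantum group lies strictly between $S_5$ and $S_5^+$. Hence, if $u$
is a $5\times5$ magic unitary whose entries do not all commute, then every
vector of $\Fix_k(u)$ that is fixed by $S_5$ belongs to $\NC_k$.
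\end{thm}

At each depth, the exceptional matrices are described by a single equation.

\begin{lem}\label{lem:Q}
For each $N$ and $k$ there is a Laurent polynomial $Q_k$ in the matrix
elements, with rational coefficients, such that a Hadamard matrix $H$ satisfies
$\Fix_k(H)\ne\NC_k$ if, and only if, $Q_k(H)=0$.
\end{lem}

\begin{proof}
The elements of $P_{rs}$ are $h_{rx}h_{sy}/(Nh_{sx}h_{ry})$. Thus
(\ref{eq:fix}) is a homogeneous linear system whose coefficients are Laurent
polynomials, and whose kernel contains $\NC_k$. Let $Q_k$ be the sum of the
squared moduli of its minors of size $N^k-\dim\NC_k$, with $\bar h_{rx}$
written as $1/h_{rx}$.
\end{proof}

\section{The first order constraints}

Let $G$ be an abelian group of order $N$, with characters $\chi_r$, $r\in G$,
labelled so that $\chi_{r+s}=\chi_r\chi_s$. Its Fourier matrix is
$F=(\chi_r(x))$. Consider a real-analytic curve of Hadamard matrices $H(t)$,
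defined on an open interval, with $H(0)=F$. Write
\begin{equation}\label{eq:curve}
h_{rx}(t)=\chi_r(x)\exp\big(itw_r(x)+O(t^2)\big),\qquad
w_r=\sum_{a\in G}d_a(r)\chi_a .
\end{equation}
Since $w_r$ is real, $d_{-a}=\bar d_a$. To first order, the orthogonality of
the rows $r$ and $r+a$ gives
\begin{equation}\label{eq:defect}
d_a(r+a)=d_a(r),
\end{equation}
so that $d_a$ is a function on $G/\langle a\rangle$.

\begin{defn}
An element $a\in G$ of prime order is \emph{active} if all the Fourier
coefficients of $d_a$ at the nontrivial characters of $G/\langle a\rangle$ are
nonzero.
\end{defn}

If $a$ is active, so is $-a$. Moreover, the differences between $d_a$ and its
translates then span all functions of mean zero on $G/\langle a\rangle$.

Functions on $G$ will be identified with diagonal matrices. Let $S_g$ be the
permutation matrix of the translation by $g$, $(S_g)_{rs}=\delta_{r-s,g}$. For
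a permutation matrix $\sigma$ and any matrix $X$, define an operator on
$(\C^N)^{\otimes k}$ by
\[
D(\sigma,X)=\sum_{j=1}^k\sigma^{\otimes(j-1)}\otimes X\otimes1^{\otimes(k-j)} .
\]
It is linear in $X$, and for $X=1-\sigma$ the sum telescopes,
\begin{equation}\label{eq:inner}
D(\sigma,1-\sigma)=1-\sigma^{\otimes k}.
\end{equation}
Finally, call $\xi$ a \emph{limit vector} if $\xi=\lim\xi_n$, where
$\xi_n\in\Fix_k(H(t_n))$ and $0\ne t_n\to0$.

\begin{prop}\label{prop:first}
A limit vector $\xi$ is fixed by every $S_g$. If $a$ is active and
$\sigma=S_a$, then
\begin{equation}\label{eq:first}
D\big(\sigma,c(1-\sigma)\big)\,\xi=0
\end{equation}
for every function $c$ that is constant on the cycles of $\sigma$.
\end{prop}

\begin{proof}
Let $f_g=\chi_g/\sqrt N$, and define $N\times N$ matrices $U_{gh}(t)$ by
$(U_{gh})_{rs}=\langle f_g,P_{rs}f_h\rangle$. In the basis $(f_g)$, the
condition (\ref{eq:fix}) becomes
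\begin{equation}\label{eq:fixU}
\sum_{g_1,\dots,g_{k-1}}
\big(U_{gg_1}\otimes U_{g_1g_2}\otimes\cdots\otimes U_{g_{k-1}h}\big)\,\xi_n
=\delta_{gh}\,\xi_n\qquad(t=t_n).
\end{equation}
By (\ref{eq:curve}), $P_{rs}$ projects onto the unit vector
\[
f_{r-s}+it\sum_{b\in G}\big(d_b(r)-d_b(s)\big)f_{r-s+b}+O(t^2).
\]
Hence $U_{gh}(0)=\delta_{gh}S_g$, and the case $g=h$ of (\ref{eq:fixU}) shows
that $S_g$ fixes $\xi$.

Now let $g=h+a$. The derivative of $(U_{gh})_{rs}$ at $t=0$ is
\[
i\big(d_a(r)-d_a(s)\big)\big(\delta_{r-s,h}-\delta_{r-s,g}\big).
\]
By (\ref{eq:defect}), $d_a$ commutes with $\sigma$. With
$d_a^h(r)=d_a(r-h)$, it follows that
\[
U_{gh}'(0)=i\,[d_a,(1-\sigma)S_h]=i\,(d_a-d_a^h)(1-\sigma)S_h .
\]
The operator on the left of (\ref{eq:fixU}) vanishes at $t=0$, and its
derivative there is
\[
\sum_{j=1}^kS_g^{\otimes(j-1)}\otimes U_{gh}'(0)\otimes S_h^{\otimes(k-j)}
=i\,D\big(\sigma,(d_a-d_a^h)(1-\sigma)\big)\,S_h^{\otimes k}.
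\]
The right side of (\ref{eq:fixU}) is exactly zero. Dividing by $t_n$ and
passing to the limit therefore gives (\ref{eq:first}) for $c=d_a-d_a^h$, for
every $h$. By (\ref{eq:inner}), it also holds for $c=1$. Since $a$ is active,
these functions span all functions on $G/\langle a\rangle$.
\end{proof}

\section{The combined constraints}

Throughout this section, $N\ge6$ is composite, the active elements are assumed
to generate $G$, and $\xi$ is a limit vector. The constraints
(\ref{eq:first}) will first be shown to imply a large permutation symmetry.

\begin{lem}\label{lem:cycle}
If $a$ is active, every cycle $\gamma$ of $\sigma=S_a$, regarded as a
permutation of $G$, fixes $\xi$.
\end{lem}

\begin{proof}
Let $p$ be the order of $a$, and $\zeta=\exp(2\pi i/p)$. Choose a basis of
$\C^N$ that consists of eigenvectors of $\sigma$, each supported on one cycle.
Consider a tensor product of basis vectors on which $\sigma$ has the
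eigenvalues $\lambda_1,\dots,\lambda_k$ and $\gamma$ has the eigenvalues
$\zeta^{m_1},\dots,\zeta^{m_k}$. It is an eigenvector of $D(\sigma,1-\gamma)$,
with eigenvalue
\[
\sum_{j=1}^k\lambda_1\cdots\lambda_{j-1}(1-\zeta^{m_j})
\equiv(1-\zeta)\sum_{j=1}^km_j\pmod{(1-\zeta)^2}
\]
in $\Z[\zeta]$. Since $1-\gamma=c(1-\sigma)$, with $c$ the indicator function
of the cycle, (\ref{eq:first}) shows that only tensors with eigenvalue zero
occur in $\xi$. For these, $1-\zeta$ divides the integer $\sum m_j$, and hence
so does $p$. They are therefore fixed by $\gamma$.
\end{proof}

\begin{prop}\label{prop:alt}
Every even permutation of $G$ fixes $\xi$.
\end{prop}

\begin{proof}
Let $a$ be active. Since $G\ne\langle a\rangle$, there is an active
$a'\notin\langle a\rangle$. For any $r\in G$, the cycles of $S_a$ and $S_{a'}$
through $r$ have only this point in common, so their commutator is a 3-cycle on
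$\{r,r+a,r+a'\}$. By Lemma \ref{lem:cycle} it fixes $\xi$. These 3-cycles
generate a transitive group, because the active elements generate $G$. A
transitive group generated by 3-cycles is the alternating group.
\end{proof}

The permutation $\sigma$ in (\ref{eq:first}) moves every letter. The decisive
step is to replace it by a permutation that moves only four. This is done by
forming a braided commutator, a device familiar from the theory of pointed Hopf
algebras \cite{AS}.

\begin{prop}\label{prop:local}
There are disjoint transpositions $\tau_1$ and $\tau_2$ such that, with
$\rho=\tau_1\tau_2$,
\begin{equation}\label{eq:local}
D(\rho,1-\tau_1)\,\xi=D(\rho,1-\tau_2)\,\xi=0 .
\end{equation}
\end{prop}

\begin{proof}
Let $a$ be active of order $p$, and $\sigma=S_a$. Label two cycles of $\sigma$
by $\Z_p\times\{1,2\}$, with $\sigma(x,e)=(x+1,e)$. Let $c$ equal $1$ on the
first cycle, $-1$ on the second, and $0$ elsewhere. Put $I=\{0\}$ if $p=2$, and
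$I=\{0,1\}$ if $p$ is odd, and let $\pi$ interchange $(x,1)$ and $(x,2)$ for
$x\in I$.

The permutation $\pi$ fixes $\xi$. For odd $p$ it is even. For $p=2$, Lemma
\ref{lem:cycle} provides a transposition that fixes $\xi$, so that all
permutations do. Define
\[
X=c(1-\sigma),\qquad\sigma'=\pi\sigma^{-1}\pi,\qquad
X'=\pi c(1-\sigma^{-1})\pi .
\]
By Proposition \ref{prop:first}, applied to $a$ and $-a$, both $D(\sigma,X)$
and $D(\sigma',X')$ annihilate $\xi$. The product $\rho=\sigma\sigma'$ equals
$\tau_1\tau_2$, where $\tau_1$ interchanges the two points with $x=0$, and
$\tau_2$ the two points with $x=|I|$.

Put $\sigma''=\sigma\sigma'\sigma^{-1}$ and $X''=\sigma X'\sigma^{-1}$, so that
$\sigma''\sigma=\rho$. For matrices $V_1,V_2,V_3$, let
\[
L(V_1,V_2,V_3)=\sum_{j<l}\rho^{\otimes(j-1)}\otimes V_1\otimes
V_2^{\otimes(l-j-1)}\otimes V_3\otimes1^{\otimes(k-l)} .
\]
Multiplying out, and sorting the terms by the relative position of the two
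distinguished factors, gives
\begin{align*}
D(\sigma,X)D(\sigma',X')&=D(\rho,XX')+L(X\sigma',\sigma',X')
+L(\sigma X',\sigma,X),\\
D(\sigma'',X'')D(\sigma,X)&=D(\rho,X''X)+L(\sigma X',\sigma,X)
+L(\sigma''X,\sigma'',X'').
\end{align*}
Since $X$ commutes with $\sigma$, and $X'$ with $\sigma'$, conjugation by
$\rho$ takes $X\sigma'$, $\sigma'$ and $X'$ to $\sigma''X$, $\sigma''$ and
$X''$. Write $L=L(X\sigma',\sigma',X')$ and $Y=XX'-X''X$. The difference of the
two products is then
\[
T=D(\rho,Y)+L-\rho^{\otimes k}L\rho^{\otimes k},
\]
and $T\xi=0$. As $\rho^2=1$,
\[
T+\rho^{\otimes k}T\rho^{\otimes k}=D(\rho,Y+\rho Y\rho),
\]
and this operator also annihilates $\xi$, because $\rho$ is even. The
calculation in Appendix 1 shows that
\begin{equation}\label{eq:Y}
Y+\rho Y\rho=4(\tau_1-\tau_2).
\end{equation}
On the other hand, $1-\rho=(1-\tau_1)+(1-\tau_2)$, and $D(\rho,1-\rho)\xi=0$ by
(\ref{eq:inner}). Together these relations give (\ref{eq:local}).
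\end{proof}

\begin{prop}\label{prop:NC}
Every limit vector belongs to $\NC_k$.
\end{prop}

\begin{proof}
Let $v_1$ and $v_2$ span the $(-1)$-eigenspaces of $\tau_1$ and $\tau_2$, and
complete them to a basis by vectors fixed by both transpositions. To a tensor
product of basis vectors associate the word in $v_1$ and $v_2$ that remains
when the other factors are deleted. The tensor is an eigenvector of
$D(\rho,1-\tau_e)$, $e=1,2$. The eigenvalue is twice the number of letters
$v_e$ in odd positions of this word, minus twice the number in even positions.

By (\ref{eq:local}), each letter occurs equally often in odd and in even
positions, for every tensor that appears in $\xi$. In particular, $\tau_1$
fixes $\xi$, and so all permutations do. The property also survives the
cancellation of two adjacent equal letters, and no nonempty alternating word
has it. The word is therefore trivial in the group
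$\Z_2*\Z_2=\langle g_1,g_2\rangle$, when $v_e$ is read as $g_e$.

Let $u$ be the magic unitary over the group algebra of $\Z_2*\Z_2$ that has the
block
\[
\frac12\begin{pmatrix}1+g_e&1-g_e\\1-g_e&1+g_e\end{pmatrix}
\]
on the two letters moved by $\tau_e$, and is the identity on the other letters.
It multiplies $v_e$ by $g_e$ and leaves the other basis vectors unchanged.
Thus $\xi\in\Fix_k(u)$, and the entries of $u$ do not all commute.

Choose a set $\Omega$ of five letters that contains those moved by $\rho$. A
\emph{section} of $\xi$ is a function on $\Omega^m$ obtained by inserting fixed
letters from outside $\Omega$ in $k-m$ of the positions. Every section is fixed
by the permutations of $\Omega$ and by the corresponding $5\times5$ block of
$u$. By Theorem \ref{thm:five}, every section belongs to $\NC_m$.

The remaining step adapts an argument of \cite{BCF}. The vectors $\delta_\nu$
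are fixed by all permutations, and their sections are zero or again of the same
form. After subtracting an element of $\NC_k$, it may thus be assumed that
$\xi$ vanishes on $\Omega^k$. By symmetry, it then vanishes on all words with
at most five different letters.

Suppose that $\xi\ne0$, and choose a word in its support with as few different
letters as possible. After a permutation, this word contains all the letters of
$\Omega$. The section through it is a combination of the $\delta_\nu$. By
minimality, this section vanishes on all words in four of the letters of
$\Omega$. The $\delta_\nu$ are independent on four letters, so the section is
zero, which is a contradiction.
\end{proof}

\section{The free families}

The results of the last two sections amount to a criterion that involves only
the tangent of the curve.

\begin{thm}\label{thm:criterion}
Let $G$ be an abelian group of composite order $N\ge6$, and let $H(t)$ be a
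real-analytic curve of Hadamard matrices through the Fourier matrix of $G$. If
the active elements generate $G$, then $H(t)$ is free for all but countably
many $t$.
\end{thm}

\begin{proof}
Suppose that $Q_k(H(t))$ vanishes identically. Choose $0\ne t_n\to0$, and unit
vectors $\xi_n\in\Fix_k(H(t_n))$ orthogonal to $\NC_k$. A subsequence converges
to a nonzero limit vector orthogonal to $\NC_k$, contrary to Proposition
\ref{prop:NC}. Each of the analytic functions $Q_k(H(t))$ therefore has a
discrete set of zeros, and Lemma \ref{lem:Q} completes the proof.
\end{proof}

It remains to find such curves. Let $N=p_1\cdots p_m$, where $m\ge3$ and the
primes $p_j$ need not be distinct. Let
$G=\Z_{p_1}\times\cdots\times\Z_{p_m}$, with standard generators $e_j$ and
characters $\chi_r(x)=\exp(2\pi i\sum r_jx_j/p_j)$. Consider the cosets
\[
C_j=e_{j+1}+\langle e_j\rangle,\qquad j\in\Z_m .
\]
They are disjoint. Indeed, if $j\ne l$, a common point of $C_j$ and $C_l$ would
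require both $l=j+1$ and $j=l+1$. For $|q|=1$, define $H_N(q)$ by
\begin{equation}\label{eq:HNq}
h_{rx}=\begin{cases}
q\,\chi_r(x)&\text{if $r\in C_j$ and $x_j=0$ for some $j$,}\\
\chi_r(x)&\text{otherwise.}
\end{cases}
\end{equation}
Each coset is modified here in the manner of Di\c{t}\u{a} \cite{Dita}, but with
a different subgroup for each coset.

\begin{prop}\label{prop:three}
The matrices $H_N(q)$ are Hadamard, and every $e_j$ is active for the curve
$H_N(e^{it})$.
\end{prop}

\begin{proof}
The indicator function of $\{x_j=0\}$ is $p_j^{-1}\sum\chi_a$, summed over
$a\in\langle e_j\rangle$. The rows in $C_j$ are therefore multiplied by a
common unimodular function, and this multiplication preserves their span. All
rows thus remain orthogonal. The same formula shows that $d_{e_j}$ is
$p_j^{-1}$ times the indicator function of $C_j$. This is a single point of
$G/\langle e_j\rangle$, so no Fourier coefficient vanishes.
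\end{proof}

For $N=2p$ no such cosets exist, but a suitable curve is supplied by the
implicit function theorem. The proof is given in Appendix 2.

\begin{prop}\label{prop:twop}
For every odd prime $p$ there is a real-analytic curve of Hadamard matrices
through the Fourier matrix of $\Z_p\times\Z_2$ for which $(1,0)$ and $(0,1)$
are active.
\end{prop}

The main result now follows.

\begin{thm}\label{thm:main}
Let $N\ge6$ be even, or let $N$ have at least three prime factors, counted with
multiplicity. Then there is a complex Hadamard matrix $H$ of order $N$ with
$G_H=S_N^+$. Its spin model subfactor has Temperley--Lieb standard invariant
and principal graph $A_\infty$. If $N$ has at least three prime factors, one
may take $H=H_N(q)$ for any transcendental $q$ of modulus one, for instance
$q=e^{i}$.
\end{thm}

\begin{proof}
Either $N=2p$ with $p$ an odd prime, or $N$ has at least three prime factors.
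Theorem \ref{thm:criterion} applies by Proposition \ref{prop:twop} or
\ref{prop:three}, and Theorem \ref{thm:known} gives the conclusions. Finally,
$Q_k(H_N(q))$ is a nonzero Laurent polynomial in $q$ with algebraic
coefficients, and so it has no transcendental zero.
\end{proof}

\begin{rem*}
For a given $k$, this polynomial has only finitely many zeros. In these orders
there are consequently matrices of roots of unity whose invariant agrees with
that of Temperley and Lieb to any prescribed depth.
\end{rem*}

\section{Special cases}

For $N=8$, the construction (\ref{eq:HNq}) gives
\[
H_8(q)=\left(\begin{array}{rrrrrrrr}
1&1&1&1&1&1&1&1\\
q&-q&1&-1&q&-q&1&-1\\
q&q&-q&-q&1&1&-1&-1\\
q&-q&-1&1&q&-q&-1&1\\
q&1&q&1&-q&-1&-q&-1\\
q&-1&q&-1&-q&1&-q&1\\
q&q&-q&-q&-1&-1&1&1\\
1&-1&-1&1&-1&1&1&-1
\end{array}\right),
\]
which is thus free for every transcendental $q$ on the unit circle.

In order 6, explicit examples are provided by Karlsson's family
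\cite{Karlsson}. It consists of the Hadamard matrices
\[
K(\theta,\phi,\psi)=\begin{pmatrix}
F_2&Z_1&Z_2\\
Z_3&\frac12Z_3AZ_1&\frac12Z_3BZ_2\\
Z_4&\frac12Z_4BZ_1&\frac12Z_4AZ_2
\end{pmatrix},\qquad
A=\begin{pmatrix}A_{11}&A_{12}\\\bar A_{12}&-\bar A_{11}\end{pmatrix},
\]
where $F_2=\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$,
$B=-F_2-A$, and
\[
A_{11}=-\tfrac12+i\tfrac{\sqrt3}2(\cos\theta+e^{-i\phi}\sin\theta),\qquad
A_{12}=-\tfrac12+i\tfrac{\sqrt3}2(-\cos\theta+e^{i\phi}\sin\theta).
\]
The block $Z_j$ is
$\left(\begin{smallmatrix}1&1\\z_j&-z_j\end{smallmatrix}\right)$ for $j=1,2$,
and the transpose of this for $j=3,4$. The phases satisfy $z_1=e^{i\psi}$ and
\[
z_3^2=\mathcal M_A(z_1^2)=\mathcal M_B(z_2^2),\qquad
z_4^2=\mathcal M_B(z_1^2)=\mathcal M_A(z_2^2),
\]
where $\mathcal M_A(z)=(A_{12}^2z-A_{11}^2)/(\bar A_{11}^2z-\bar A_{12}^2)$,
and likewise for $B$. These M\"obius maps are nondegenerate outside a null set
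of parameters, and in particular for $\phi=\pi/2$, $\sin\theta\ne0$. The
$z_j^2$ are then determined, and all choices of signs give equivalent matrices.

\begin{thm}\label{thm:six}
The matrix $K(\theta,\phi,\psi)$ is free for almost every
$(\theta,\phi,\psi)$. The matrix $K(t,\pi/2,t)$ is free whenever $e^{it}$ is
transcendental.
\end{thm}

\begin{proof}
Let $\phi=\pi/2$. Then
\[
A_{11}=B_{12}=-\tfrac12+i\tfrac{\sqrt3}2e^{-i\theta},\qquad
A_{12}=B_{11}=-\tfrac12-i\tfrac{\sqrt3}2e^{-i\theta},
\]
so that $\mathcal M_B(z)=\mathcal M_A(1/z)$, and one may take $z_2=1/z_1$. At
$\theta=\psi=0$ the denominators of $\mathcal M_A(z_1^{\pm2})$ are nonzero, and
both values equal 1. With $z_3$ and $z_4$ chosen near 1, the matrix is
therefore real-analytic in $(\theta,\psi)$ near the origin.

Label the columns by $(b,y)\in\Z_3\times\Z_2$ in lexicographic order. Label the
rows by $(n,\epsilon)=(0,0),(0,1),(1,0),(2,1),(2,0),(1,1)$, and let
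$\omega=\exp(2\pi i/3)$. For $\theta=0$ one finds $z_3=z_4=1$, and the matrix
elements are
\[
\omega^{nb}(-1)^{\epsilon y}\exp\big(i\psi\,\epsilon\,s(b)\big),\qquad
\big(s(0),s(1),s(2)\big)=(0,1,-1).
\]
For $\psi=0$ one finds $z_3=z_4=e^{-i\theta}$, and the elements are
\[
\omega^{nb}(-1)^{\epsilon y}\exp\big(-i\theta\,y\,(1-\delta_{n0})\big).
\]
In these exponents, $\epsilon$ and $y$ take the values 0 and 1. The curve
$K(t,\pi/2,t)$ thus passes through the Fourier matrix of $\Z_3\times\Z_2$, with
$w=\epsilon s(b)-y(1-\delta_{n0})$. Hence $d_{(1,0)}$ is a nonzero multiple of
$\epsilon$, and $d_{(0,1)}=(1-\delta_{n0})/2$. Both generators are active, and
by Theorem \ref{thm:criterion} the curve contains free matrices with
$\sin t\ne0$.

Now form the product of $Q_k(K)$ over the sign choices for $z_2$, $z_3$ and
$z_4$. It vanishes if, and only if, $\Fix_k(K)\ne\NC_k$, and it involves these
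phases only through $z_j^{\pm2}$. On the nondegenerate parameter set it is
therefore a quotient of trigonometric polynomials in $(\theta,\phi,\psi)$, with
algebraic coefficients and nonvanishing denominator. The numerator is not
identically zero on the curve $(t,\pi/2,t)$. Its zeros therefore form a null
set, and they include no point of the curve at which $e^{it}$ is
transcendental.
\end{proof}

An exceptional set cannot be avoided, since the family contains the Fourier
matrices and their twisted tensor products. These are not free
\cite{Burstein,BBwalk}. By \cite{Haagerup}, every Hadamard matrix of order 3, 4
or 5 is of this kind. Six is thus the smallest order greater than two in which
a free matrix exists.

\section{Summary and outlook}

Spin model subfactors with principal graph $A_\infty$ have been shown to exist,
in a set of orders that has density one and includes all even orders from 6 on.
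Freeness is also typical wherever it occurs. By Lemma \ref{lem:Q}, almost every
member of a connected real-analytic family is free as soon as one member is.

The projections $P_{rs}$ have rank one, so a free matrix gives an inner
faithful flat model of $S_N^+$ by $N\times N$ matrices. The inner faithfulness
of the universal flat model was conjectured in \cite{BN}, and established in
\cite{BCF} for $N\le5$ and $N\ge10$. Theorem \ref{thm:main} adds the cases
$N=6$ and $N=8$.

The orders that remain undecided are the primes $N\ge7$ and the products of two
odd primes. In prime order the Fourier matrix is isolated, so a different
starting point would be needed. The method also does not decide whether a real
Hadamard matrix, or a matrix of roots of unity, can be free for $N>2$.

\section*{Appendix 1: The matrix $Y$}

In order to verify (\ref{eq:Y}), note that all the matrices involved preserve
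the span of the two chosen cycles and its orthogonal complement. On the
complement, $X=X'=0$ and $\tau_1=\tau_2=1$. Identify the span with
$\C^p\otimes\C^2$.

Let $S$ be the cyclic shift on $\C^p$. Let $\eta$ be the diagonal matrix equal
to $-1$ on $I$ and to $1$ elsewhere, and put $\eta_j=S^j\eta S^{-j}$. On
$\C^2$, let $J=\operatorname{diag}(1,-1)$, and let $\Pi_\pm$ be the projections
onto $(1,\pm1)$, so that $J\Pi_\pm=\Pi_\mp J$. Then
\begin{align*}
\sigma&=S\otimes1,&X&=(1-S)\otimes J,\\
\pi&=1\otimes\Pi_++\eta\otimes\Pi_-,&
\rho&=1\otimes\Pi_++\eta\eta_1\otimes\Pi_-,
\end{align*}
and
\[
X'=\eta(1-S^{-1})\otimes J\Pi_++(1-S^{-1})\eta\otimes J\Pi_- .
\]
With $\Delta=2-S-S^{-1}$, multiplication gives
\begin{align*}
XX'&=(1-S)\eta(1-S^{-1})\otimes\Pi_++\Delta\eta\otimes\Pi_-,\\
X''X&=(1-S)\eta(1-S^{-1})\otimes\Pi_++\eta_1\Delta\otimes\Pi_- .
\end{align*}
Since $S\eta=\eta_1S$ and $\eta_1S^{-1}=S^{-1}\eta_2$, it follows that
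\[
Y=\big(2(\eta-\eta_1)-S^{-1}(\eta-\eta_2)\big)\otimes\Pi_- .
\]
Conjugation by $\eta\eta_1$ fixes the first term. It takes
$S^{-1}(\eta-\eta_2)$ to $S^{-1}\eta\eta_2(\eta-\eta_2)=-S^{-1}(\eta-\eta_2)$.
Hence
\[
Y+\rho Y\rho=4(\eta-\eta_1)\otimes\Pi_- .
\]
The function $\eta-\eta_1$ equals $-2$ at $x=0$, equals $2$ at $x=|I|$, and
vanishes elsewhere. The right side is therefore
$4\big((1-\tau_2)-(1-\tau_1)\big)$, as claimed.

\section*{Appendix 2: The curves of order $2p$}

Label the rows by $(n,\epsilon)$ and the columns by $(b,y)$, both in
$\Z_p\times\Z_2$, so that $F$ has the elements
$\exp(2\pi inb/p)(-1)^{\epsilon y}$. Define two commuting involutions of the
set of matrix positions,
\[
\alpha(n,\epsilon;b,y)=(-n,\epsilon;-b,y),\qquad
\beta(n,\epsilon;b,y)=(-n,\epsilon+1;b,y+1).
\]
The maps
\[
U\mapsto U\circ\alpha,\qquad
U\mapsto-(-1)^{\epsilon+y}\,\overline{U\circ\beta}
\]
are commuting real-linear isometric involutions. They fix $F$, and preserve the
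manifold $\mathcal U=\{U:UU^\dagger=N\}$. Near $F$, their common fixed set
$\mathcal U_0\subset\mathcal U$ is a real-analytic manifold, whose tangent space
consists of the fixed tangent vectors.

Let $\mathcal W$ be the space of real matrices with zero row and column sums,
and let $\mathcal W_0$ be the subspace invariant under $\alpha$ and $\beta$.
The map $\mu(U)=(|U_{rx}|^2-1)$ from $\mathcal U$ to $\mathcal W$ is
equivariant, and its zeros are the Hadamard matrices.

For real $w$, let $wF$ denote the elementwise product. The vector $iwF$ is
tangent to $\mathcal U$ if, and only if, $(wF)F^\dagger$ is self-adjoint, which
is the condition (\ref{eq:defect}). Such vectors lie in the kernel of $d\mu$.
All tangent vectors at $F$ have the form $iEF$ with $E$ self-adjoint, and
\[
\sum_{r,x}w_r(x)\,d\mu(iEF)_{rx}
=2\operatorname{Re}\operatorname{tr}\big(iEF(wF)^\dagger\big).
\]
Hence $w\in\mathcal W$ is orthogonal to the image of $d\mu$ under precisely the
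same condition (\ref{eq:defect}). Its solutions in $\mathcal W$ are
\[
w=(-1)^\epsilon f(b)+(-1)^yg(n),
\]
with $f$ and $g$ of mean zero. Invariance under $\beta$ requires $f=0$ and $g$
odd, while invariance under $\alpha$ requires $g$ even. The orthogonal
complement of the image thus contains no nonzero invariant vector.

It follows that $\mathcal W_0$ lies in the image of $d\mu$. By averaging, it is
the image of the fixed tangent vectors, so $\mu:\mathcal U_0\to\mathcal W_0$ is
a submersion at $F$. Its zero set is then, near $F$, a real-analytic manifold
of Hadamard matrices. Its tangent space contains every $iwF$ for which $w$
satisfies (\ref{eq:defect}), $w\circ\alpha=w$ and $w\circ\beta=-w$. These
conditions hold for
\[
w=(-1)^\epsilon\delta_{b0}+(-1)^y\delta_{n0}.
\]
A real-analytic curve with this tangent has $d_{(1,0)}=(-1)^\epsilon/p$ and
$d_{(0,1)}=\delta_{n0}$. Both generators are therefore active, which proves
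Proposition \ref{prop:twop}.

\end{document}
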